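\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{df}[theo]{Definition}

\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\fM}{\mathfrak M}

\title{Strongly outer automorphisms of arbitrary AF~algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An automorphism of an AF algebra, not necessarily simple or unital, has the Rohlin property if and only if no non-zero power is weakly inner in a traceable factor representation. Such automorphisms are classified up to outer conjugacy by their action on the dimension group, and the actions which occur are determined.
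\end{abstract}

\section{Introduction}

Evans and Kishimoto \cite{EK}, following \cite{C,EEK}, proved that two automorphisms of a stable AF algebra with totally ordered dimension group are outer conjugate when they scale the trace by the same factor $\lambda\neq1$. They did so by establishing a Rohlin property. In this paper we find the exact range of validity of both results, for all automorphisms of all AF algebras.

Let $A$ be an AF algebra. A factor representation $\pi$ of $A$ is \emph{traceable} if $\pi(q)$ is a non-zero finite projection of $\pi(A)''$ for some projection $q\in A$. The factor then has a semifinite trace $\Tr$, and we call $\Tr\circ\pi$ an \emph{extremal trace} of $A$. (For simple $A$ these are the usual extremal densely defined lower semi-continuous traces.) An automorphism $\gamma$ is \emph{weakly inner} in $\pi$ if $\pi\circ\gamma=\Ad W\circ\pi$ for a unitary $W\in\pi(A)''$. We call $\alpha$ \emph{strongly outer} if no non-zero power of $\alpha$ is weakly inner in any traceable factor representation.

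We shall show that $\alpha$ has the Rohlin property if and only if it is strongly outer (Theorem \ref{main}). If $\alpha$ and $\beta$ are strongly outer and $\alpha_*=\beta_*$ on $K_0(A)$, then $\alpha=\Ad U\circ\sigma\circ\beta\circ\sigma^{-1}$ with $\sigma_*=\id$ and $U$ arbitrarily close to $1$ (Theorem \ref{conj}). An automorphism $\phi$ of the scaled dimension group comes from a strongly outer automorphism exactly when it has no periodic elementary primitive ideal (Theorem \ref{range}). For such $\phi$, \emph{all} the automorphisms inducing $\phi$ are outer conjugate if and only if no non-zero power of $\phi$ fixes an extremal trace (Theorem \ref{sharp}). The last statement is the sharp form of the theorem of \cite{EK}.

Bratteli and Kishimoto \cite{BK} extended \cite{EK} to simple stable AF algebras with finitely many extremal rays of traces, under a further condition on the scaling factors. Nawata \cite{N} proved the analogue for the stabilized Razak--Jacelon algebra. For unital simple algebras the Rohlin property was derived from strong outerness in \cite{K1,K2,K3,Mat} under restrictions on the traces and on $\alpha_*$, and the weaker conclusion of finite Rokhlin dimension was obtained in \cite{GHV,W} for certain Bauer simplices of traces. Recently the restrictions on traces were removed from equivariant $\mathcal Z$-stability \cite{OAI,G1}. Gardella \cite{G2} then classified strongly outer amenable actions of groups with the Haagerup property on unital simple stably finite classifiable $C^*$-algebras, by equivariant $KK$-theory and traces. Our classification overlaps with his when $A$ is unital and simple. We treat only single automorphisms of AF algebras, but we assume neither a unit, nor simplicity, nor $\mathcal Z$-stability, and we obtain towers of projections. Our proofs do not depend on the results of \cite{OAI,G1,G2}.

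There are two difficulties. The first is to pass from outerness at each trace to an estimate which is uniform in the traces, and is dealt with in Section 3. Normalized sums of commuting elements of trace zero, a device taken from \cite{OAI} (see the account in \cite{G1}), compress arbitrarily many central sequences into two. Such elements do not exist where the relative commutants have characters, and there we use instead the greedy colouring of a graph of bounded degree, as in \cite{KST}.

The second difficulty, treated in Section 4, is to remove a remainder which is small in trace. As in Kishimoto's argument \cite{K1} we join the remainder to a tower by a partial isometry. That argument needs cyclic towers, which need not exist here. We show instead that after a small rotation into the tower the remainder is small in every invariant \emph{state}, and conclude by the homotopy method of Moser \cite{Mo}. In Section 5 and at the beginning of Section 6 we adapt the stability argument of \cite{HO,EK} and the intertwining argument of \cite{EK} to our towers. The rest of Section 6 contains the results on range and sharpness.

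\section{Central sequences}

Throughout, $A$ is a non-zero separable AF algebra, and $A^+=A+\mathbb C1$ is obtained by adjoining a new unit even if $A$ has one. Automorphisms and representations are extended unitally. For a trace $\tau$ we write $\|x\|_\tau=\tau(x^*x)^{1/2}$. Let $(A_n)$ be an increasing sequence of non-zero finite-dimensional subalgebras with dense union $\cA$, let $1_n$ be the unit of $A_n$, and put
$$
C_n=A^+\cap A_n',\qquad D_{n,m}=(A_m+\mathbb C1)\cap A_n',\qquad \cC_n=\bigcup_{m\ge n}D_{n,m}.
$$
Then $\cC_n$ is dense in $C_n$ and its projections form a lattice. Let $T_n$ be the set of tracial states $\tau$ of $C_n$ with $\tau(1_n)=1$. Restriction maps $T_n$ into $T_m$ for $m\geq n$.

Call an automorphism $\gamma$ \emph{adapted} if $\gamma^{\pm1}(A_n)\subset A_{n+1}$ for all $n$. Then $\gamma^{\pm1}(\cC_{n+1})\subset\cC_n$. Every automorphism becomes adapted after composing it with $\Ad U$, for a unitary $U\in A+1$ as close to $1$ as we wish, and passing to a subsequence of $(A_n)$; see \cite[Remark 2.3]{EK} or \cite[III.3.5]{D}.

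Let $F$ be the quotient of the $C^*$-algebra of bounded sequences $(x_k)$ in $A^+$ with $\|[x_k,a]\|\to0$ for all $a\in A$ by the ideal of those with $\|x_ka\|\to0$ for all $a\in A$ (cf.\ \cite{Kir}). It is unital, and $(1_k)$ represents its unit. Automorphisms of $A$ act on $F$, and inner ones act trivially. We write $T(F)$ for the tracial states of $F$ and $[e]$ for the Murray--von Neumann class of a projection $e$.

\begin{df}\label{rohlin}
An automorphism $\alpha$ of $A$ has the \emph{Rohlin property} if for each $k\geq1$ there are projections $e_0,\dots,e_{k-1},f_0,\dots,f_k\in F$ with sum $1$ such that $\alpha(e_j)=e_{j+1}$ for $j<k-1$ and $\alpha(f_j)=f_{j+1}$ for $j<k$.
\end{df}

This is the form of the definition used in \cite{K3,N}; see Remark \ref{cyclic} for a comparison with \cite{EK}. We need four facts about $F$.

\medskip
(F1) If $m_k\geq n_k\to\infty$, then $\fM=\prod_kD_{n_k,m_k}$ is a product of matrix algebras which maps unitally into $F$. We call its image a \emph{block subalgebra}. The block subalgebras are directed upwards and their union is $F$. Projections and unitaries of a block subalgebra lift to $\fM$, where we may use Borel functional calculus and compare ranks. In particular, for projections $e_1,\dots,e_s,c,r\in F$:
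\begin{itemize}
\item there is a projection $e$ with $e\geq e_i$ for all $i$ and $[e]\leq\sum[e_i]$;
\item there is a projection $c'\leq c$ with $c'r=0$ and $[c]\leq[c']+[r]$.
\end{itemize}
Moreover $Kx\leq Ky$, with $K\ge1$, implies $x\leq y$ for classes $x,y$ of projections over $F$. Indeed, $\fM$ has real rank zero, stable rank one and unperforated $K_0$, and these properties pass together to its quotients.

\medskip
(F2) By the Dixmier property, the centre-valued trace $\Phi$ of $\fM$ descends to the block subalgebra. \emph{If $x=x^*\in F$ and $\rho(x)>c$ for all $\rho\in T(F)$, then $\Phi(x)-c$ is positive and invertible in all sufficiently large block subalgebras.} Otherwise a cofinal family of them would have tracial states with value at most $c$ at $x$, and a cluster point of their state extensions would belong to $T(F)$. The same argument shows that $T(F)\neq\emptyset$.

\medskip
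(F3) \emph{For countable sets $\mathcal X,\mathcal S\subset F$ there is a unital endomorphism $\varphi$ of $F$, commuting with the automorphisms of $A$, such that $\varphi(\mathcal X)$ commutes with $\mathcal S$. Given $x$ and $c$ as in} (F2)\emph{, we can also arrange that}
$$
\rho(q\varphi(x))\geq c\rho(q)\qquad(\rho\in T(F),\ 0\leq q\in\mathcal S).
$$
Take $\varphi((x_k))=(x_{m(k)})$ with $m(k)$ growing fast enough. For the inequality, (F2) and the Dixmier property give a convex combination $\sum t_iw_ixw_i^*\geq c$ of unitary conjugates of $x$; add $x$ and the $w_i$ to $\mathcal X$.

\medskip
(F4) Consider finitely many $*$-polynomial equations, with coefficients in $F$, in some unknowns and their translates under an automorphism of $A$. If they can be solved by contractions in $F$ up to an arbitrarily small error, then they can be solved exactly by contractions. This is the usual diagonal argument \cite{Kir}.

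\begin{lem}\label{inner}
Let $\pi$ be a traceable factor representation and $q\in A$ a projection with $\pi(q)$ non-zero and finite. If $\gamma$ is weakly inner in $\pi$, then $\|\pi((\gamma(x_k)-x_k)q)\|_{\Tr}\to0$ for every bounded central sequence $(x_k)$ in $A^+$.
\end{lem}
\begin{proof}
We suppress $\pi$. Since $[x_k,q]=[x_k,q]q+q[x_k,q]$, we have $\|x_k\zeta-\zeta x_k\|_{\Tr}\to0$ for $\zeta\in AqA$. These vectors span a dense subspace of $L^2(\pi(A)'',\Tr)$ because $\pi(A)''$ is a factor, so the same holds for all $\zeta\in L^2$. If $W$ implements $\gamma$, then $\gamma(x_k)q=Wx_k(W^*q)$ is asymptotic in $L^2$ to $qx_k$, and hence to $x_kq$.
\end{proof}

\section{Wandering projections}

Let $\gamma$ be an adapted automorphism. A projection $p$ is \emph{$(l,\delta)$-wandering} if $\|p\gamma^j(p)\|\leq\delta$ for $0<|j|\leq l$, and \emph{$l$-wandering} if this holds with $\delta=0$. When $l$ is understood we write
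$$
\hat p=\sum_{|j|\leq l}\gamma^j(p).
$$

\begin{lem}\label{merge}
Let $c_1,\dots,c_s\in\cC_{n+ls}$ be $(l,\delta)$-wandering projections. There is an $(l,\delta)$-wandering projection $p\in\cC_{n+l}$, which is an orthogonal sum of subprojections of the $c_i$, such that $\tau(c_i)\leq\tau(\hat p)$ for all $i$ and all tracial states $\tau$ of $C_n$. The same holds with all these algebras replaced by $F$.
\end{lem}
\begin{proof}
Put $p_1=c_1$ and inductively
$$
r_i=\bigvee_{|j|\leq l}\gamma^j(p_{i-1}),\qquad c_i'=c_i\wedge(1-r_i),\qquad p_i=p_{i-1}+c_i'\in\cC_{n+l(s-i+1)}.
$$
Then $\tau(c_i)\leq\tau(c_i')+\tau(r_i)\leq\tau(\hat p_i)$. For $0<|j|\leq l$ we have
$$
p_i\gamma^j(p_i)=p_{i-1}\gamma^j(p_{i-1})+c_i'\gamma^j(c_i').
$$
The two terms have orthogonal left supports and orthogonal right supports, so the sum has norm at most $\delta$. Take $p=p_s$. In $F$, choose $r_i$ and $c_i'$ by (F1).
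\end{proof}

If $q$ is a minimal projection of $A_n$ with central support $z$ in $A_n$, then $x\mapsto qx$ is an isomorphism of $zC_n$ onto $qAq$. Hence an extreme point $\tau$ of $T_n$ has the form $\tau(x)=\tau_0(qx)$, for such a $q$ and an extreme tracial state $\tau_0$ of $qAq$. Let $\pi_\tau$ be the GNS representation of the state $a\mapsto\tau_0(qaq)$ of $A$. In $\pi_\tau(A)''$ the projection $\pi_\tau(q)$ has central support one, and its corner is the finite factor associated with $\tau_0$. Thus $\pi_\tau$ is a traceable factor representation.

\begin{lem}\label{random}
Let $K$ be a closed face of $T_n$, and suppose that $\gamma$ is not weakly inner in $\pi_\tau$ for any extreme point $\tau$ of $K$. Then there are unitaries $x_1,\dots,x_L\in\cC_{n+1}$ such that
$$
\frac1L\sum_{i=1}^L\|\gamma(x_i)-x_i\|_\tau^2>1\qquad(\tau\in K).
$$
\end{lem}
\begin{proof}
Let $G_m$ be a finite group of unitaries spanning $D_{n+1,m}$, and put
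$$
g_m(\tau)=|G_m|^{-1}\sum_{x\in G_m}\tau(\gamma(x)x^*)=\|P_m1\|_\tau^2.
$$
Here $P_m$ is the projection of $L^2(C_n,\tau)$ onto the space of $\xi$ with $\gamma(x)\xi=\xi x$ for all $x\in D_{n+1,m}$. The $g_m$ are continuous affine functions which decrease to an upper semi-continuous affine function $g\geq0$. It suffices to show that $g$ vanishes at the extreme points of $K$. For then $g=0$ on $K$ by Bauer's maximum principle, some $g_m$ is less than $1/2$ on $K$ by Dini's theorem, and we take the elements of $G_m$.

Suppose that $g(\tau)>0$ for an extreme point $\tau$ of $K$. Let $\cM=\pi_\tau(A)''$, and suppress $\pi_\tau$. The contractions $P_m1$ converge in $L^2$ to a non-zero $\xi\in q\cM q$ with $\gamma(x)\xi=\xi x$ for $x\in C_{n+1}$. Choose a minimal central projection $z$ of $A_{n+1}$ with $\xi z\neq0$. Since $z\in C_{n+1}$, we have $\xi z=\gamma(z)\xi z$. So, with matrix units $(e_{ij})$ for $zA_{n+1}$, some $\eta=\gamma(e_{1i})\xi e_{j1}$ is non-zero. Put $e=e_{11}$. Since $eAe=eC_{n+1}$,
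$$
\gamma(a)\eta=\eta a\qquad(a\in eAe).
$$
The corners of $\cM$ are factors, so $\eta^*\eta$ and $\eta\eta^*$ are scalar multiples of $e$ and $\gamma(e)$. We may therefore assume that $\eta$ is a partial isometry from $e$ to $\gamma(e)$. Then $W(ae\zeta)=\gamma(a)\eta\zeta$, for $a\in A$ and vectors $\zeta$, defines a unitary which commutes with $\cM'$ and implements $\gamma$. This is a contradiction.
\end{proof}

In the next two statements $l=1$, and we assume that \emph{$\gamma$ is not weakly inner in any traceable factor representation}. A character means a one-dimensional representation.

\begin{lem}\label{char}
For every $n$ there are $m>n$, a $1$-wandering projection $p\in\cC_{n+1}$, and a partial isometry $y\in D_{n,m}$ which is a sum of commutators in $D_{n,m}$, such that
$$
\tau(1-yy^*)\leq\tau(\hat p)\qquad(\tau\in T_n).
$$
\end{lem}
\begin{proof}
Let $t$ be the number of simple summands of $A_n$ and let $N=n+3t+1$. Fix a summand, with unit $z$ and a minimal projection $q$, and let $X$ be the compact space of characters $\chi$ of $C_n$ with $\chi(z)=1$. These have the form $\chi(x)=\chi_0(qx)$ with $\chi_0$ a character of $qAq$.

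If $B\supset A_n$ is a finite-dimensional subalgebra of $A$, then $\chi\in X$ is determined by its restriction to $A^+\cap B'$. Indeed, the restriction determines the minimal central projection $z'$ of $B$ with $\chi_0(qz')=1$. As $qz'Bqz'$ has a character, $qz'$ is minimal in $B$, and so $qz'Aqz'=qz'(A^+\cap B')$.

Let $\Omega$ be the character space of $C_N$, which is compact and totally disconnected. Define continuous maps $r,s:X\to\Omega$ by $r(\chi)=\chi|C_N$ and $s(\chi)=\chi\circ\gamma|C_N$. They are injective, by the preceding paragraph with $B=A_N$ and $B=\gamma(A_N)$. Lemma \ref{random} for $T_{N-1}$ shows that $r(\chi)\neq s(\chi)$. Thus the pairs $\{r(\chi),s(\chi)\}$ are the edges of a closed graph on $\Omega$, without loops and of degree at most two.

This graph has a continuous colouring with three colours. To see this, partition $\Omega$ into finitely many clopen sets containing no edge, and colour them one after another. In the set about to be coloured, the points with an already coloured neighbour of a given colour form a closed set. These three closed sets have empty intersection, so we can choose a clopen partition subordinate to their complements.

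Lift the three colour classes to projections $e_1,e_2,e_3\in\cC_N$, and put $c_i=e_i\wedge(1-\gamma(e_i))\in\cC_{n+3t}$. Each $c_i$ is $1$-wandering. For $\chi\in X$ we have $\chi(c_i)=\chi(e_i)(1-\chi(\gamma(e_i)))=\chi(e_i)$, which is $1$ for some $i$. Apply Lemma \ref{merge} to the $3t$ projections coming from all the summands. We obtain a $1$-wandering $p\in\cC_{n+1}$ with $\chi(\hat p)\geq1$ for every character $\chi\in T_n$.

By compactness, for large $m$ we have $\hat p\in D_{n,m}$ and $\chi(\hat p)\geq1$ for every character $\chi$ of $D_{n,m}$ with $\chi(1_n)=1$. Let $y$ be zero in the one-dimensional summands of $D_{n,m}$, and a unitary of trace zero in each of the others.
\end{proof}

The number $L$ in Lemma \ref{random} depends on $n$. The point of the next result is that four elements suffice for every $n$.

\begin{prop}\label{four}
There are $a_1,\dots,a_4\in F$ such that $\sum_i\|\gamma(a_i)-a_i\|_\rho^2\geq1/20$ for all $\rho\in T(F)$.
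\end{prop}
\begin{proof}
Fix $n$, and take $x_1,\dots,x_L\in D_{n+1,N}$ from Lemma \ref{random} with $K=T_n$. Choose successively $n_1<m_1<n_2<\dots<m_L$ with $n_1\geq N+3L$ and $n_{i+1}\geq m_i+2$, where $m_i$, $p_i$ and $y_i\in D_{n_i,m_i}$ are given by Lemma \ref{char} for $n_i$. Lemma \ref{merge}, applied to the $3L$ projections $\gamma^j(p_i)$ with $|j|\leq1$, gives a $1$-wandering $p\in\cC_{n+1}$ such that
$$
\tau(1-y_iy_i^*)\leq3\tau(\hat p)\qquad(\tau\in T_n,\ 1\leq i\leq L).
$$
Put
$$
X=L^{-1/2}\sum_ix_iy_i,\qquad Y=L^{-1/2}\sum_iy_i,
$$
and let $\tau\in T_n$. Both $D_{n_i,m_i}$ and $\gamma(D_{n_i,m_i})$ commute with all $x_j,\gamma(x_j)$, and with $y_j,\gamma(y_j)$ for $j\neq i$. As $y_i$ is a sum of commutators, $\tau$ vanishes on any word in these elements and their adjoints which contains, for some $i$, exactly one letter from $y_i,y_i^*,\gamma(y_i),\gamma(y_i)^*$.

In particular the vectors $\xi_i=\gamma(x_iy_i)-x_iy_i$ are mutually orthogonal in $L^2(C_n,\tau)$, and so are the vectors $\eta_i=\gamma(y_i)-y_i$. From $(\gamma(x_i)-x_i)y_i=\xi_i-\gamma(x_i)\eta_i$ we get
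$$
\|\gamma(x_i)-x_i\|_\tau^2\leq2\|\xi_i\|_\tau^2+2\|\eta_i\|_\tau^2+4\tau(1-y_iy_i^*).
$$
Averaging over $i$ gives
\begin{equation}\label{XY}
1\leq2\|\gamma(X)-X\|_\tau^2+2\|\gamma(Y)-Y\|_\tau^2+12\tau(\hat p).
\end{equation}

Let $Z$ be any of $X,Y,\gamma(X),\gamma(Y)$. There are at most $3L^2$ quadruples of indices in which no index occurs exactly once, so $\tau(|Z|^4)\leq3$. Let $Z'=Zg(|Z|)$ with $g(t)=\min(1,4/t)$. Then $\|Z'\|\leq4$, and $\|Z-Z'\|_\tau^2\leq3/256$ because $(t-4)_+\leq t^2/16$. Hence (\ref{XY}) implies
$$
1-\tfrac{72}{256}\leq6\|\gamma(X')-X'\|_\tau^2+6\|\gamma(Y')-Y'\|_\tau^2+12\tau(\hat p).
$$
Also $\hat p\leq|\gamma(p)-p|^2+|p-\gamma^{-1}(p)|^2$. Let $a_{1,n},\dots,a_{4,n}\in\cC_n$ be $X',Y',p,\gamma^{-1}(p)$. Then $h_n=\sum_i|\gamma(a_{i,n})-a_{i,n}|^2\in\cC_n$ satisfies $\tau(h_n)>1/20$ for all $\tau\in T_n$.

By compactness, the centre-valued trace of $h_n$ in some $D_{n,m(n)}$ is at least $1_n/20$. So the class $h$ of $(h_n)$ satisfies $\Phi(h)\geq1/20$ in a block subalgebra, and $\rho(h)\geq1/20$ for $\rho\in T(F)$. Let $a_i$ be the class of $(a_{i,n})_n$.
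\end{proof}

From now on ``wandering'' and $\hat p$ refer to $\alpha$.

\begin{prop}\label{marker}
If $\alpha$ is strongly outer, then for every $l$ there is an $l$-wandering projection $p\in F$ with $\rho(\hat p)\geq1/2$ for all $\rho\in T(F)$.
\end{prop}
\begin{proof}
Let $1\leq j\leq l$ and $\rho\in T(F)$. Proposition \ref{four} applies to an adapted inner perturbation of $\alpha^j$. Since $F$ is the closed span of its projections, there is a projection $e$ with $\|\alpha^j(e)-e\|_\rho>0$. Replacing $e$ by $1-e$ if necessary, we have $\rho(e(1-\alpha^j(e))e)>\eta$ for some $\eta>0$. Lift $e$ and $\alpha^j(e)$ as in (F1), and let $c\leq e$ be the image of the spectral projection of this positive element for $[\eta,1]$. Then $\rho(c)>0$ and $\|c\alpha^j(c)\|\leq\|c\alpha^j(e)\|\leq(1-\eta)^{1/2}$.

Call a finite family of projections \emph{full} if every $\rho\in T(F)$ is non-zero on its sum. By compactness, for each $j$ there is a full family whose members satisfy $\|c\alpha^j(c)\|<1$. Given two full families $\{c\}$ and $\{c'\}$, we can choose $\varphi$ by (F3) so that all translates of the $\varphi(c')$ commute with all translates of the $c$, and so that $\{c\varphi(c')\}$ is full. For $c''=c\varphi(c')$ and all $j$,
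$$
\|c''\alpha^j(c'')\|\leq\|c\alpha^j(c)\|\,\|c'\alpha^j(c')\|.
$$
Iterating, for any $\delta>0$ we obtain $(l,\delta)$-wandering projections $c_1,\dots,c_s$ and $\kappa\in(0,1)$ with $\sum_i\rho(c_i)>\kappa$ for all $\rho\in T(F)$.

Let $p$ be any $(l,\delta)$-wandering projection. By (F1) there is a projection $q$, orthogonal to $\alpha^j(p)$ for $|j|\leq l$, with $\rho(q)\geq1-\rho(\hat p)$ for all $\rho$. By (F3) choose $\varphi$ so that the $\varphi(c_i)$ commute with $q$ and $\sum_i\rho(q\varphi(c_i))\geq\kappa\rho(q)$. Lemma \ref{merge}, applied to the $q\varphi(c_i)$, gives an $(l,\delta)$-wandering $r\leq q$ with $\rho(\hat r)\geq\kappa\rho(q)/s$. Then $p+r$ is $(l,\delta)$-wandering, as in the proof of that lemma, and
$$
1-\rho(\hat p+\hat r)\leq(1-\kappa/s)(1-\rho(\hat p))\qquad(\rho\in T(F)).
$$
Starting from $p=0$, we reach after finitely many steps an $(l,\delta)$-wandering $p$ with $\rho(\hat p)>1/2$ for all $\rho$.

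By (F2), $[1]\leq2\sum_{|j|\leq l}[\alpha^j(p)]$. So there are contractions $v_{ij}$, for $i=1,2$ and $|j|\leq l$, with
$$
\alpha^j(p)v_{ij}=v_{ij},\qquad\sum v_{ij}^*v_{ij}=1.
$$
As $\delta$ was arbitrary, (F4) gives a solution of these equations with $p$ an $l$-wandering projection. The equations imply $1=\sum\rho(v_{ij}v_{ij}^*)\leq2\rho(\hat p)$.
\end{proof}

\section{Rohlin property}

For $x\in F$ let $\|x\|_\#$ be the supremum of $\|x\|_\rho$ over the $\alpha$-invariant $\rho\in T(F)$. For a unitary $u\in F$ put
$$
d(u)=\inf\{\|u-v\alpha(v^*)\|\,;\ v\text{ a unitary in }F\}.
$$
The function $d$ is $1$-Lipschitz, and $d(v^*u\alpha(v))=d(u)$ for unitaries $v$. We shall show that $d=0$ when $\alpha$ is strongly outer. The first lemma stacks towers of rapidly decreasing heights, in the manner of \cite{OW}.

\begin{lem}\label{bulk}
Let $\alpha$ be strongly outer and $u\in F$ a unitary. There are unitaries $w\in F$ with $\|w^*u\alpha(w)-1\|_\#$ arbitrarily small.
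\end{lem}
\begin{proof}
We claim that for every $i\geq0$ and $\epsilon>0$ there are $x\in F$ and a projection $Q$, commuting with all $\alpha^j(u)$, such that
$$
x^*x=xx^*=1-Q,\qquad\|u\alpha(x)-x\|_\#<\epsilon,\qquad\rho(Q)\leq(5/6)^i+\epsilon
$$
for all invariant $\rho\in T(F)$. The lemma follows with $w=x+Q$.

For $i=0$ take $x=0$. Assume the claim for $i$. Choose $N$ with $4N^{-1/2}<\epsilon$, and take $x,Q$ for $i$ and $\epsilon'=\epsilon/(6N)$. Since $1-\alpha(Q)=|u\alpha(x)|^2$, we have $\|\alpha(Q)-Q\|_\#\leq2\epsilon'$. By Proposition \ref{marker} and (F3) there is an $(N-1)$-wandering $p$, all of whose translates commute with $u$ and $Q$, such that $\rho(Q\hat p)\geq\rho(Q)/3$ for all $\rho$. With $u_0=1$ and $u_{j+1}=u\alpha(u_j)$, put
$$
P=\sum_{j=0}^{N-1}\alpha^j(p),\quad y=\sum_{j=0}^{N-1}u_j\alpha^j(p),\quad x'=x+Qy,\quad Q'=Q(1-P).
$$
Then $x'^*x'=x'x'^*=1-Q'$, and $Q'$ commutes with all $\alpha^j(u)$. Moreover
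$$
u\alpha(x')-x'=(u\alpha(x)-x)+(\alpha(Q)-Q)u\alpha(y)+Q(u_N\alpha^N(p)-p),
$$
so $\|u\alpha(x')-x'\|_\#\leq3\epsilon'+2N^{-1/2}<\epsilon$. Finally $\hat p\leq P+\alpha^{-N}(P)$, so for invariant $\rho$,
$$
\rho(Q)/3\leq\rho(QP)+\rho(\alpha^N(Q)P)\leq2\rho(QP)+2N\epsilon'.
$$
Hence $\rho(Q')\leq\frac56\rho(Q)+N\epsilon'\leq(5/6)^{i+1}+\epsilon$.
\end{proof}

In the next two lemmas $\beta$ is an automorphism of an arbitrary unital $C^*$-algebra.

\begin{lem}\label{moser}
Let $h=h^*$ and $m\geq1$. Put $\beta_t=\Ad e^{ith}\circ\beta$ and $k_t=\frac1m\sum_{j=0}^{m-1}\beta_t^j(h)$. There is a unitary $v$ such that
$$
\|v^*e^{ih}\beta(v)-1\|\leq\max_{0\leq t\leq1}\|k_t\|,
$$
and the same inequality holds in $\|\cdot\|_\rho$ for every tracial state $\rho$.
\end{lem}
\begin{proof}
The self-adjoint element $y_t=\sum_{j=0}^{m-1}(1-\frac{j+1}m)\beta_t^j(h)$ satisfies $y_t-\beta_t(y_t)=h-k_t$. Let $v_t$ be the unitary solution of $\dot v_t=iy_tv_t$ with $v_0=1$. Then $w_t=v_t^*e^{ith}\beta(v_t)$ satisfies $w_0=1$ and
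$$
\dot w_t=iv_t^*(h-y_t+\beta_t(y_t))v_tw_t=iv_t^*k_tv_tw_t.
$$
Integrate, and take $v=v_1$.
\end{proof}

\begin{lem}\label{rotate}
Let $L\geq1$, and let $S$ and $f$ be equivalent projections such that the $\beta^j(f)$, $|j|\leq L$, are mutually orthogonal and orthogonal to $S$. If $h=h^*=ShS$ and $\|h\|\leq\pi$, there is a unitary $v$ with
$$
\|e^{ih}-v\beta(v^*)\|\leq21L^{-1/3}.
$$
\end{lem}
\begin{proof}
Let $V^*V=S$, $VV^*=f$ and $\delta=L^{-1/3}$. Put
$$
g=\exp(\delta(V-V^*)),\qquad g_t=e^{ith}g,\qquad\beta_t=\Ad g_t\circ\beta.
$$
Then $\|g-1\|\leq\delta$ and $g_t-1$ is supported by $S+f$. Therefore $\beta_t(\beta^{j-1}(f))=\beta^j(f)$ for $0<|j|\leq L$, and $\beta_t(\beta^{-1}(f))=g_tfg_t^*$.

Let $\omega$ be any $\beta_t$-invariant state. It is constant on $f,\dots,\beta^L(f)$, and also on $\beta^{-L}(f),\dots,\beta^{-1}(f)$. So $\omega(f)\leq1/L$ and $\omega(g_tfg_t^*)\leq1/L$. Now $gV=(\cos\delta)V-(\sin\delta)S$ and $e^{ith}V=V$, whence
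$$
(\sin\delta)e^{ith}S=(\cos\delta)V-g_tV.
$$
Applying the seminorm $x\mapsto\omega(xx^*)^{1/2}$, we get $\omega(S)\leq4/(L\sin^2\delta)$. Thus $|\omega(h)|\leq\pi\omega(S)\leq18\delta$.

It follows that, for large $m$, $\|\frac1m\sum_{j<m}\beta_t^j(h)\|\leq19\delta$ for all $t\in[0,1]$. Otherwise there would be $m_k\to\infty$, $t_k\to t$ and states $\psi_k$ such that the states $m_k^{-1}\sum_{j<m_k}\psi_k\circ\beta_{t_k}^j$ have modulus greater than $19\delta$ at $h$; but their cluster points are $\beta_t$-invariant. Lemma \ref{moser}, for the automorphism $\Ad g\circ\beta$, now gives $v$ with $\|v^*e^{ih}g\beta(v)g^*-1\|\leq19\delta$. Removing $g$ and $g^*$ costs at most $2\delta$.
\end{proof}

\begin{lem}\label{small}
Let $\alpha$ be strongly outer and $\epsilon>0$. There is $\eta_0>0$ such that $d(u)\leq2\epsilon$ for every unitary $u\in F$ with $\|u-1\|_\#<\eta_0$.
\end{lem}
\begin{proof}
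Choose $L$ with $84L^{-1/3}<\epsilon$. Put
$$
l=4L-1,\qquad K=2l+1,\qquad\eta=\frac1{4K(10L+1)},
$$
and choose $\eta_0$ with $4\eta_0^2<\epsilon^2\eta$.

We first pass from invariant traces to all traces. Write $u=e^{ih_0}$ with $\|h_0\|\leq\pi$, so that $\|h_0\|_\#\leq\pi\eta_0/2$. By compactness, for large $m$ we have $\frac1m\sum_{j<m}\rho(\alpha^j(h_0^2))\leq4\eta_0^2$ for all $\rho\in T(F)$. Since inner automorphisms preserve traces, Lemma \ref{moser} gives $u'=v^*u\alpha(v)$ with $\|u'-1\|_\rho\leq2\eta_0$ for all $\rho\in T(F)$. Cut a lift of $u'$ by its spectral projection for $\{z;\,|z-1|>\epsilon\}$. This yields a projection $S$ and $h=h^*=ShS$ with
$$
\|h\|\leq\pi,\qquad\|u'-e^{ih}\|\leq\epsilon,\qquad\rho(S)<\eta\quad(\rho\in T(F)).
$$
It remains to show that $d(e^{ih})\leq\epsilon$.

Take an $l$-wandering projection from Proposition \ref{marker}. By (F1) it has a subprojection $p$ which is orthogonal to $\alpha^j(S)$ for $|j|\leq5L$ and satisfies
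$$
\rho(\hat p)>1/2-K(10L+1)\eta=1/4\qquad(\rho\in T(F)).
$$
By (F2), in some block subalgebra containing $h$, $S$ and the $\alpha^j(p)$, $|j|\leq l$, the elements $\Phi(\hat p)-1/4$ and $\eta-\Phi(S)$ are positive and invertible. Lift these projections to $\fM$. There are orthogonal central projections of $\fM$, indexed by $|j|\leq l$, whose images $z_j$ have sum $1$, such that on the $j$th of them the lift of $\alpha^j(p)$ has normalized rank at least $1/(4K)$ and the lift of $S$ has normalized rank at most $\eta\leq1/(4K^2)$. So the projections $S_j=z_jS$ commute with $h$, have sum $S$, and satisfy $K[S_j]\leq[\alpha^j(p)]$.

Consequently $K\sum_j[\alpha^{-j}(S_j)]\leq K[p]$. By (F1) there are mutually orthogonal projections $p_j\leq p$ with $\alpha^j(p_j)$ equivalent to $S_j$. Divide $\{-l,\dots,l\}$ into four intervals $I_1,\dots,I_4$ of at most $2L$ integers each, and put
$$
S^{(r)}=\sum_{j\in I_r}S_j,\qquad f^{(r)}=\sum_{j\in I_r}\alpha^j(p_j).
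$$
For fixed $r$ the projections $\alpha^{i+j}(p_j)$, with $|i|\leq L$ and $j\in I_r$, are mutually orthogonal. Indeed, two exponents differ by at most $l$, and if they are equal then the indices $j$ differ. These projections are also orthogonal to $S$, since $|i+j|\leq5L$.

Let $u_r=\exp(ih(S^{(1)}+\dots+S^{(r)}))$ and $u_0=1$. As $u_{r-1}-1$ is supported by $S$, the automorphism $\beta=\Ad u_{r-1}\circ\alpha$ satisfies $\beta^i(f^{(r)})=\alpha^i(f^{(r)})$ for $|i|\leq L$. Lemma \ref{rotate}, applied to $\beta$, $S^{(r)}$, $f^{(r)}$ and $hS^{(r)}$, gives a unitary $v$ with
$$
\|u_r-vu_{r-1}\alpha(v^*)\|\leq21L^{-1/3}.
$$
Hence $d(e^{ih})=d(u_4)\leq84L^{-1/3}<\epsilon$.
\end{proof}

\begin{theo}\label{main}
For an automorphism $\alpha$ of an AF algebra $A$ the following are equivalent:
\begin{enumerate}
\item $\alpha$ is strongly outer;
\item every unitary of $F$ has the form $v\alpha(v^*)$ for a unitary $v\in F$;
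\item $\alpha$ has the Rohlin property.
\end{enumerate}
\end{theo}
\begin{proof}
(1)$\Rightarrow$(2). Lemmas \ref{bulk} and \ref{small} give $d=0$, and (F4) applies.

(2)$\Rightarrow$(3). Let $\theta=2/(2k+1)$. By (2) for the scalar $e^{2\pi i\theta}$, there is a unitary $w$ with $\alpha(w)=e^{-2\pi i\theta}w$. By (F1), $w=e^{2\pi ia}$ with $0\leq a\leq1$. Put $a_j=\alpha^j(a)$ and $\lambda_j=e^{2\pi ij\theta}$, so that $w=\lambda_je^{2\pi ia_j}$.

Each $a_j$ commutes with $w$, and $g(w)a_j\in C^*(w)$ whenever $g$ is a continuous function on the circle vanishing at $\lambda_j$. Hence $g(w)[a_i,a_j]=0$ if $g$ vanishes at $\lambda_i$ or at $\lambda_j$. The points $\lambda_0,\dots,\lambda_{k+1}$ are distinct, so $a_0,\dots,a_{k+1}$ commute.

For $0\leq j\leq k$ let $b_j=a_{j+1}-a_j+\theta=\alpha^j(b_0)$. Then $e^{2\pi ib_j}=1$ and $\theta-1\leq b_j\leq\theta+1$, so the $b_j$ are commuting projections. Telescoping gives
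$$
\sum_{j=0}^{k-1}b_j\leq1+k\theta<2,\qquad\sum_{j=0}^kb_j\geq(k+1)\theta-1>0.
$$
Thus $b_0,\dots,b_{k-1}$ are mutually orthogonal, and $f_k=1-\sum_{j<k}b_j$ satisfies $f_k\leq b_k$. Put $f_j=\alpha^{j-k}(f_k)$ and $e_j=b_j-f_j$ for $0\le j<k$.

(3)$\Rightarrow$(1). Suppose that $\alpha^n$, $n\geq1$, is weakly inner in $\pi$, with $\pi$ and $q$ as in Lemma \ref{inner}. Take towers with $k>n$. Each projection $c$ in them lies under a translate of $e_0+f_0$, so $c\alpha^n(c)=0$ and $c=c(c-\alpha^n(c))$. By Lemma \ref{inner}, a sequence $(c_i)$ representing $c$ satisfies $\|\pi(c_iq)\|_{\Tr}\to0$. This is impossible, since these finitely many projections have sum $1$.
\end{proof}

\begin{rem}\label{cyclic}
In \cite{EK} the top of each tower is required to return to the bottom of the same tower. That property implies strong outerness by the last paragraph of the proof, and hence implies Definition \ref{rohlin}. It cannot be used in Theorem \ref{main}. For example, let $\alpha$ come from a homeomorphism of the Cantor set all of whose non-zero powers are minimal. Then $\alpha$ is strongly outer, but no non-zero power fixes a non-trivial projection.
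\end{rem}

\section{Stability}

\begin{theo}\label{stable}
Let $\alpha$ be a strongly outer automorphism of $A$, let $\cG\subset A$ be finite, and let $\epsilon>0$. There are $n$ and $\delta>0$ with the following property. If $U\in A+1$ is a unitary with $\|[U,x]\|\leq\delta\|x\|$ for $x\in A_n$, then there is a unitary $V\in A+1$ with
$$
\|U-V\alpha(V^*)\|<\epsilon,\qquad\|[V,x]\|<\epsilon\quad(x\in\cG).
$$
If $\cG$ is empty, no commutation condition on $U$ is needed.
\end{theo}
\begin{proof}
Choose $k$ with $\pi/k<\epsilon/2$. After small perturbations we may assume that $\alpha$ is adapted, that $\cG\subset A_m$, and that $U\in\cC_n$ with $n=m+2k+2$. (If $\cG$ is empty we only assume $U\in\cA+1$, and ignore the commutation statements below.)

Let $U_0=1$ and $U_{j+1}=U\alpha(U_j)$. For $l=k,k+1$ write $\alpha^{-l}(U_l^*)=e^{ih_l}$, with $h_l=h_l^*\in A\cap\cC_{n-l}$ and $\|h_l\|\leq\pi$. The unitaries
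$$
V_j^{(l)}=U_j\alpha^j(e^{ijh_l/l})\in A+1\qquad(0\leq j\leq l)
$$
commute with $A_m$. They satisfy $V_0^{(l)}=V_l^{(l)}=1$ and $\|U\alpha(V_j^{(l)})-V_{j+1}^{(l)}\|\leq\pi/k$.

The product of an element of $F$ with an element of $A$ is well defined in $A_\infty=\ell^\infty(A)/c_0(A)$. Take towers from Theorem \ref{main}, and put
$$
V=1+\sum_{j=0}^{k-1}e_j(V_j^{(k)}-1)+\sum_{j=0}^kf_j(V_j^{(k+1)}-1).
$$
This is a unitary in $A_\infty+1$ commuting with $A_m$. Because $V_0^{(l)}=V_l^{(l)}=1$,
$$
U\alpha(V)-V=\sum_{j=0}^{k-1}\alpha(e_j)\bigl(U\alpha(V_j^{(k)})-V_{j+1}^{(k)}\bigr)
+\sum_{j=0}^k\alpha(f_j)\bigl(U\alpha(V_j^{(k+1)})-V_{j+1}^{(k+1)}\bigr),
$$
which has norm at most $\pi/k$. Represent $V$ by a sequence of unitaries in $A+1$ and take a sufficiently late term.
\end{proof}

\section{Outer conjugacy}

Two automorphisms are \emph{outer conjugate} if one is conjugate to a perturbation of the other by a unitary multiplier. This relation preserves strong outerness. We use two facts from \cite{El}: every automorphism of the scaled dimension group $K_0(A)$ lifts to $A$; and two embeddings of a finite-dimensional algebra into $A$ which agree on $K_0$ are conjugate by a unitary in $A+1$.

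\begin{theo}\label{conj}
Let $\alpha$ and $\beta$ be strongly outer automorphisms of an AF algebra $A$ with $\alpha_*=\beta_*$, and let $\epsilon>0$. There are an automorphism $\sigma$ with $\sigma_*=\id$ and a unitary $U\in A+1$ such that
$$
\|U-1\|<\epsilon,\qquad\alpha=\Ad U\circ\sigma\circ\beta\circ\sigma^{-1}.
$$
\end{theo}
\begin{proof}
Given Theorem \ref{stable}, this is the argument of \cite[Theorem 4.1]{EK}; we include it for completeness. Let $(x_i)$ be dense in the unit ball of $A$, and let $\epsilon_n=2^{-n-2}\epsilon$. Start with $\gamma_0=\alpha$, $\gamma_1=\beta$, $B_{-1}=0$, $\cG_0=\emptyset$, $\sigma_{-2}=\sigma_{-1}=\id$ and $z_{-2}=z_{-1}=1$.

At step $n\geq0$ we have $\gamma_{n+1}=\gamma_n$ on $B_{n-1}$. Let $\cG_{n+1}$ consist of $z_{n-1}-1$ and of $x_i,\sigma_{n-1}(x_i)$ for $i\leq n+1$. Choose $B_n=A_m\supset B_{n-1}$, with $m>n$, so large that the conclusion of Theorem \ref{stable} for $(\gamma_{n+1},\cG_{n+1},\epsilon_{n+1})$ holds for all unitaries in $A+1$ commuting with $\gamma_{n+1}(B_n)$. Choose a unitary $u_n\in A+1$ so that $\gamma_{n+2}=\Ad u_n\circ\gamma_n$ agrees with $\gamma_{n+1}$ on $B_n$. Then $u_n$ commutes with $\gamma_n(B_{n-1})$. So there is a unitary $v_n\in A+1$, commuting with $\cG_n$ up to $\epsilon_n$, such that $w_n=u_n\gamma_n(v_n)v_n^*$ satisfies $\|w_n-1\|<\epsilon_n$. Put
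$$
\sigma_n=\Ad v_n\circ\sigma_{n-2},\qquad z_n=w_nv_nz_{n-2}v_n^*.
$$
By induction $\gamma_{n+2}=\Ad z_n\circ\sigma_n\circ\gamma_r\circ\sigma_n^{-1}$, where $r\in\{0,1\}$ is the parity of $n$.

By the choice of $\cG_n$, along each parity $\sigma_n$ and $\sigma_n^{-1}$ converge pointwise and $z_n$ converges in norm. Denote the limits by $\sigma',z'$ for even $n$ and by $\sigma'',z''$ for odd $n$. Then $\|z'-1\|+\|z''-1\|\leq\epsilon/2$. The whole sequence $(\gamma_n)$ converges pointwise, so
$$
\Ad z'\circ\sigma'\circ\alpha\circ\sigma'^{-1}=\Ad z''\circ\sigma''\circ\beta\circ\sigma''^{-1}.
$$
Take $\sigma=\sigma'^{-1}\circ\sigma''$ and $U=\sigma'^{-1}(z'^*z'')$.
\end{proof}

\begin{cor}\label{scaling}
Let $\alpha$ be an automorphism of an AF algebra $A$ such that $\tau\circ\alpha^n\neq\tau$ for every extremal trace $\tau$ and every $n\neq0$. Then $\alpha$ has the Rohlin property, and the conclusion of Theorem \ref{conj} holds for every automorphism $\beta$ with $\beta_*=\alpha_*$. The hypothesis is satisfied in each of the following cases:
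\begin{enumerate}
\item $\alpha$ scales each extremal trace $\tau$ by a factor $\lambda_\tau\neq1$;
\item $A$ is simple and $\alpha$ fixes no non-zero densely defined lower semi-continuous trace.
\end{enumerate}
\end{cor}
\begin{proof}
The automorphism $\beta\alpha^{-1}$ is approximately inner, so $\alpha$ and $\beta$ act in the same way on lower semi-continuous traces. An automorphism which is weakly inner in $\pi$ fixes $\Tr\circ\pi$. Hence $\alpha$ and $\beta$ are strongly outer, and Theorems \ref{main} and \ref{conj} apply. Case (1) is clear. In case (2), if $\tau\circ\alpha^n=\tau$ with $n\geq1$, then $\sum_{j=0}^{n-1}\tau\circ\alpha^j$ is invariant.
\end{proof}

We turn to the range of the invariant. Call a primitive ideal \emph{elementary} if it is the kernel of an irreducible representation whose image contains the compact operators. A simple algebra has no such ideal unless it is itself an algebra of compact operators. An automorphism $\phi$ of the scaled dimension group acts, through any lift, on the primitive ideals and on the extremal traces. Call $\phi$ \emph{admissible} if no non-zero power of $\phi$ fixes an elementary primitive ideal.

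\begin{lem}\label{perturb}
Suppose that $\alpha(\cA)=\cA$ and that $\alpha_*$ is admissible. Let $j,n\geq1$ and $d=512j^3$. There are a unitary $u\in\cC_n$ and a finite set $\cG$ of contractions in $\cC_n$ such that $\beta=\Ad u\circ\alpha$ satisfies $\beta^j(\cG)\subset\cC_n$ and
$$
\max_{x\in\cG}\|\beta^j(x)-x\|_\tau^2\geq1/(4d)\qquad(\tau\in T_n).
$$
\end{lem}
\begin{proof}
Passing to a subsequence after $A_n$, we may assume that $\alpha^{\pm1}(A_k)\subset A_{k+1}$ for $k\geq n$. Let $N=n+2j+1$. Let $K$ be the closed face of $T_N$ consisting of the traces which vanish on the common kernel of the representations of $C_N$ of dimension less than $d$. For an extreme point $\tau$ of $K$, the finite corner used to define $\pi_\tau$ is a matrix algebra. So $\ker\pi_\tau$ is elementary, and $\alpha^j$ is not weakly inner in $\pi_\tau$. Lemma \ref{random}, for $\alpha^j$ and the sequence $A_N,A_{N+j},\dots$, gives unitaries $x_1,\dots,x_L\in\cC_{N+j}$ such that $H=\frac1L\sum_i|\alpha^j(x_i)-x_i|^2$ satisfies $\tau(H)>1$ on $K$.

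For large $m$, the normalized trace of $H$ is at least $1$ in every summand of $1_ND_{N,m}$ of size less than $d$, because as $m\to\infty$ such traces cluster only in $K$. Let $z$ be the sum of the units of these summands. Let $e\in D_{N,m}$ be a projection of rank $\lfloor s/d\rfloor$ in each summand of size $s$. Then $e$ has trace at most $1/d$ for every tracial state of $C_N$, and
$$
\tau(H)\geq\tau(z),\qquad\tau(e)\geq\tau(1-z)/(2d)\qquad(\tau\in T_N).
$$

Since $(j+1)/d<1$, a comparison of ranks in a large $D_{N-j,m'}$ gives mutually orthogonal projections $e_0=e,e_1,\dots,e_j$ with $e_i$ equivalent to $\alpha^i(e)$ in $\cC_{N-j}$. Then $\alpha(e_i)$ is equivalent to $e_{i+1}$ in $\cC_{n+j}$. Choose a unitary $u\in\cC_{n+j}$ with $u\alpha(e_i)u^*=e_{i+1}$ for $i<j$, and with $u-1$ supported by the join of these $2j$ projections. Then $\|u-1\|_\tau^2\leq8j/d$ for all tracial states $\tau$ of $C_{n+j}$. Hence $\beta^j=\Ad u'\circ\alpha^j$, where $u'=u\alpha(u)\cdots\alpha^{j-1}(u)\in\cC_n$ satisfies $\|u'-1\|_\tau\leq1/8$ for $\tau\in T_n$.

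Let $\cG=\{x_1,\dots,x_L,e\}$ and $\tau\in T_n$. If $\tau(z)\geq1/2$, then $\|\beta^j(x_i)-x_i\|_\tau\geq2^{-1/2}-1/4$ for some $i$. Otherwise $\|\beta^j(e)-e\|_\tau^2=\tau(e_j+e)\geq1/(4d)$.
\end{proof}

\begin{theo}\label{range}
For any AF algebra $A$, the map $\alpha\mapsto\alpha_*$ induces a bijection from the outer conjugacy classes of strongly outer automorphisms of $A$ onto the conjugacy classes of admissible automorphisms of the scaled dimension group.
\end{theo}
\begin{proof}
An irreducible representation whose image contains the compact operators is traceable, and it is determined up to unitary equivalence by its kernel. So an automorphism fixing the kernel is weakly inner in it. Thus $\alpha_*$ is admissible if $\alpha$ is strongly outer. Injectivity follows from Theorem \ref{conj} and \cite{El}.

Let $\phi$ be admissible, and let $\alpha_0$ be a lift with $\alpha_0(\cA)=\cA$. Let $(j_m)$ take every positive integer value infinitely often. Construct $\alpha_m=\Ad u_m\circ\alpha_{m-1}$ and $\cG_m$ by applying Lemma \ref{perturb} to $\alpha_{m-1}$, $j_m$ and an integer $n_m\geq m$. Take $n_m$ so large that $\alpha_m^{\pm1}=\alpha_{m-1}^{\pm1}$ on $A_m$ and on the finite sets $\alpha_k^i(\cG_k)$ for $k<m$ and $0\leq i\leq j_k$. Then $\alpha_m$ converges to an automorphism $\alpha$ with $\alpha_*=\phi$, and $\alpha^{j_m}=\alpha_m^{j_m}$ on $\cG_m$.

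Let $\pi$ be a traceable factor representation, and choose a projection $q\in\cA$ and normalize $\Tr$ so that $\Tr\pi(q)=1$. For large $m$, the functional $x\mapsto\Tr\pi(qx)$ belongs to $T_{n_m}$. Fix $j$, and choose a suitable $x_m\in\cG_m$ for each large $m$ with $j_m=j$. This gives a bounded central sequence with
$$
\|\pi((\alpha^j(x_m)-x_m)q)\|_{\Tr}^2\geq1/(2048j^3).
$$
By Lemma \ref{inner}, $\alpha^j$ is not weakly inner in $\pi$.
\end{proof}

Finally we show that for admissible $\phi$ the hypothesis of Corollary \ref{scaling} cannot be weakened. If $A$ is simple and is not an algebra of compact operators, this covers every $\phi$.

\begin{theo}\label{sharp}
Let $\phi$ be an admissible automorphism of the scaled dimension group of an AF algebra $A$. The automorphisms of $A$ inducing $\phi$ are all outer conjugate to each other if and only if no non-zero power of $\phi$ fixes an extremal trace.
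\end{theo}
\begin{proof}
One direction is Corollary \ref{scaling}. For the other, let $\alpha$ be a lift of $\phi$ with $\alpha(\cA)=\cA$. Suppose that $\tau=\Tr\circ\pi$ is an extremal trace and that $n\geq1$ is minimal with $\tau\circ\alpha^n=\tau$. By the proof of Theorem \ref{range}, $\phi$ has a strongly outer lift, so it suffices to find a lift which is not strongly outer.

The representations $\pi\circ\alpha^i$, $0\leq i<n$, are mutually disjoint. Otherwise $\tau\circ\alpha^i=c\tau$ for some $0<i<n$ and $c>0$, and $c^n=1$ contradicts minimality. So $\Pi=\bigoplus_{i<n}\pi\circ\alpha^i$ generates $\cM=\bigoplus_{i<n}\pi(A)''$. The automorphism $\alpha^n$ extends to a $\Tr$-preserving automorphism $\kappa$ of $\pi(A)''$, and $\alpha$ extends to $\cM$ by
$$
(y_0,\dots,y_{n-1})\mapsto(y_1,\dots,y_{n-1},\kappa(y_0)).
$$
Let $\theta$ be the same map with $\kappa$ replaced by the identity, so that $\theta^n=\id$. As $\kappa$ preserves the trace of a factor with separable predual, it agrees with an inner automorphism on each finite-dimensional subalgebra.

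Consider triples $(\beta,B,W)$, where $\beta$ is a perturbation of $\alpha$ by a unitary of $\cA+\mathbb C1$, $B\subset\cA$ is a finite-dimensional subalgebra, and $W\in\cM$ is a unitary such that
$$
\Pi\circ\beta=\Ad W\circ\theta\circ\Pi\quad\text{on }B.
$$
By the preceding paragraph every pair $(\beta,B)$ can be completed to a triple.

Given a triple and a larger $B'$, complete $(\beta,B')$ to $(\beta,B',W')$. Then $WW'^*$ commutes with $\Pi(\beta(B))$. By Kaplansky's density theorem it is a strong-$*$ limit of unitaries $\Pi(u)$ with $u\in(\cA+\mathbb C1)\cap\beta(B)'$. Thus $(\Ad u\circ\beta,B',\Pi(u)W')$ is a triple whose automorphism agrees with $\beta$ on $B$, and whose unitary is as close to $W$ as we wish in the strong-$*$ topology. The same step applies to $(\beta^{-1},\beta(B),\theta^{-1}(W^*))$, with $\alpha^{-1},\theta^{-1}$ in place of $\alpha,\theta$, and enlarges $\beta(B)$.

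Alternating the two steps, we obtain triples $(\beta_m,B_m,W_m)$ with $B_m$ increasing, $\beta_{m+1}=\beta_m$ on $B_m$, and $\bigcup B_m=\bigcup\beta_m(B_m)=\cA$. The unitary group of $\cM$ is Polish in the strong-$*$ topology, so we can arrange that $W_m$ converges to a unitary $W$. Then $\beta=\lim\beta_m$ is an automorphism with $\beta_*=\phi$ and $\Pi\circ\beta=\Ad W\circ\theta\circ\Pi$. Since $\theta^n=\id$, the power $\beta^n$ is weakly inner in $\pi$.
\end{proof}

\end{document}
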